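# Faithful specializations of the Lawrence–Krammer–Bigelow representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, the Lawrence–Krammer–Bigelow representation of $B_n$ remains faithful on each curve $t=q^r$ with $r$ a positive rational. A two-colour version shows that suitable finite-dimensional $R$-matrices give faithful representations of all braid groups. For $n=4$ we remove the transcendental parameter altogether: the representation is faithful and discrete for every real $q\in(0,1)$ and all sufficiently small $t>0$. Hence $B_4$ and $\mathrm{Aut}(F_2)$ are linear over $\mathbb Z$.

## 1. Introduction

Let $\rho_{q,t}$ be the Lawrence–Krammer–Bigelow representation of $B_n$, of dimension $\binom n2$. We use Krammer's matrices [K, §3], so our $t$ is the negative of Bigelow's.

**Known results.** Bigelow [B] proved that $\rho_{q,t}$ is faithful when $q,t$ are independent variables. Krammer [K] proved this for real $q\in(0,1)$ and $t$ a variable. Zheng [Z] extended Bigelow's theorem to the higher Lawrence representations. Jackson and Kerler [JK] obtained $\rho_{q,t}$ from the $R$-matrix of an infinite-dimensional generic Verma module. A recent preprint [BBB] proves faithfulness of the one-variable Burau representation of $B_4$. All these results need a transcendental parameter.

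**New results.**

**Theorem A.** For all $n\ge2$ and all positive integers $r,s$, the representation
$$\rho_{z^r,z^s}:B_n\to GL_{\binom n2}(\mathbb Z[z^{\pm1}])$$
is faithful.

One cannot allow $s=0$. That case is the symmetric square of the Burau representation, which is unfaithful for $n\ge5$ [B2].

**Theorem B.** Let $\mathfrak g$ be a complex simple Lie algebra, with long roots of squared length $2$. Let $V$ be a finite-dimensional irreducible module whose highest weight pairs nontrivially with each of two adjacent simple roots. If $e^{2\pi i/\kappa}$ is transcendental, then the Knizhnik–Zamolodchikov (KZ) monodromy representation $B_n\to GL(V^{\otimes n})$ with parameter $\kappa$ is faithful for every $n\geq 2$.

By the Drinfeld–Kohno theorem [EFK], the $R$-matrix of the corresponding $U_q(\mathfrak g)$-module is therefore faithful on every $B_n$, for generic $q$. This covers the adjoint module of $\mathfrak{sl}_3$, and every regular dominant weight in rank at least two.

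**Theorem C.** For every $q\in(0,1)$ there is $t_0>0$ such that $\rho_{q,t}:B_4\to GL_6(\mathbb R)$ is faithful with discrete image for **every** $t\in(0,t_0)$.

**Corollary D.** $B_4$ embeds in $GL_6(\mathbb Z[\frac12])$ and in $GL_{12}(\mathbb Z)$. The group $\mathrm{Aut}(F_2)$ embeds in $GL_{24}(\mathbb Z)$.

*Proof.* Take $t=q^{6j-4}$ with $j$ large, and $q=\frac12$ or $q=(\sqrt5-1)/2$. The latter is a unit of $\mathbb Z[q]\cong\mathbb Z^2$, so we may restrict scalars. The full twist acts by $t^2q^8=q^{12j}$. Multiplying each generator's matrix by $q^{-j}$ thus gives a faithful representation of $B_4$ modulo its centre. This quotient has index two in $\mathrm{Aut}(F_2)$ [DFG], and we induce. ∎

To my knowledge, no finite-dimensional $R$-matrix was known to be faithful on all braid groups, and $B_4$ was not known to be linear over a number field. I do not prove Theorem C for $n\ge5$, and I do not compute $t_0$.

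Section 2 refines Bigelow's covering argument for forks and noodles. Section 4 is independent of it and builds on Krammer's positivity at $t=0$.

## 2. One variable suffices

Let $D$ be a disc with a set $P$ of $n$ interior punctures. A *noodle* $N$ is an embedded arc in $D\setminus P$ joining two fixed boundary points. Let $T$ be an embedded arc joining two punctures and otherwise avoiding $P\cup\partial D$.

Choose coordinates in which $N$ is the horizontal diameter. Isotope $T$ to meet $N$ minimally, vertically, at points $z_1,\dots,z_l$ with signs $\epsilon_i$. Let $T'$ be a close parallel copy with the same endpoints, meeting $N$ at $z'_1,\dots,z'_l$. Write $T^\circ,T'^\circ$ for the open arcs.

Let $\lambda_{ik}$ be the loop that follows $T$ from $z_i$ to $z_k$ and returns along $N$. Choose integers $a_i$ with
$$a_k-a_i=\sum_{p\in P}\operatorname{wind}(\lambda_{ik},p).$$
Choose a continuous branch of $\arg(y-x)$ on $T^\circ\times T'^\circ$, and let $\pi b_{ij}$ be its value at $(z_i,z'_j)$. Then $b_{ij}\in\mathbb Z$. Since $T'$ stays on one side of $T$, we have $\epsilon_i\epsilon_j=(-1)^{b_{ii}+b_{jj}}$. Put
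$$Q=\sum_{i,j}\epsilon_i\epsilon_j\,q_1^{a_i}q_2^{a_j}\tau^{b_{ij}}.$$

**Lemma 2.1.** If $b_{ij}>b_{ii}$, there is $k$ with $a_k>a_i$ and $b_{kj}\ge b_{ij}$. If $b_{ij}>b_{jj}$, there is $k$ with $a_k>a_j$ and $b_{ik}\ge b_{ij}$.

The inequality for $a$ is Bigelow's. We need the simultaneous control of $b$.

*Proof.* By symmetry between $T$ and $T'$, it suffices to prove the first statement. Translate $z_i$ to $0$. On the half of $T$ that leaves $0$ and contains $z_j$, take a continuous polar angle $\varphi$, with initial value $\varphi_0\in\frac\pi2+\pi\mathbb Z$. For a suitable branch,
$$\pi b_{ii}=\varphi_0\pm\tfrac\pi2,\qquad \pi b_{ij}=\varphi(z_j).$$
So $\varphi(z_j)\ge\varphi_0+\frac\pi2$. Let $z_k$ be the first point on this half of $T$ where $\varphi=\varphi_0+\frac\pi2$.

Cut off the corner of $\lambda_{ik}$ at $0$ by a small quarter circle, and lift under $w\mapsto e^w$. The lift of the $N$-part runs leftwards along the line $\operatorname{Im}w=\varphi_0+\frac\pi2$. The rest is an embedded arc below that line. The lift is therefore a counterclockwise Jordan curve, bounding a disc $\Omega$. By the argument principle, all winding numbers of $\lambda_{ik}$ are nonnegative; restoring the corner only adds a positively oriented quarter disc.

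If $\exp(\Omega)$ missed $P$, then $\lambda_{ik}$ would be null-homotopic in the punctured disc. By the bigon criterion this contradicts minimality. Hence $a_k>a_i$.

Finally, let $y^\pm$ be mirror-image points just above and below $z'_j$. The $N$-part of $\lambda_{ik}$ contributes opposite amounts to the winding numbers about them. Thus
$$b_{kj}-b_{ij}=\operatorname{wind}(\lambda_{ik},y^+)+\operatorname{wind}(\lambda_{ik},y^-)\ge0.\qquad∎$$

For the rest of this section, $z\in\mathbb C$ is transcendental and $(q_1,q_2,\tau)=(z^{r_1},z^{r_2},z^{r_3})$, where the $r_i$ are positive integers.

**Lemma 2.2.** If $l>0$, then $Q\neq0$.

*Proof.* Let $(i,j)$ maximize $r_1a_i+r_2a_j+r_3b_{ij}$. Lemma 2.1 gives $b_{ij}\le\min(b_{ii},b_{jj})$. Comparing with the pairs $(i,i)$ and $(j,j)$ gives first $a_i=a_j$, and then $b_{ii}=b_{ij}=b_{jj}$. Hence every term of maximal degree in $z$ has sign $+1$. ∎

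**Lemma 2.3.** Suppose $g\in B_n$ has the following property: whenever $T$ is disjoint from $N$, the arc $gT$ can be isotoped off $N$. Then $g$ is central.

*Proof.* Let $T_i$ be the arc whose half twist is $\sigma_i$. Noodles cutting off one puncture show that $gT_i$ has the same endpoints as $T_i$. A noodle disjoint from $T_i$ and cutting off just these two endpoints then puts $gT_i$ in the same twice-punctured disc as $T_i$. So $gT_i$ is isotopic to $T_i$, and $g$ commutes with $\sigma_i$. ∎

*Proof of Theorem A.* By [B, §§2.1, 4], pairing with $N$ is a $\mathbb Z[q^{\pm1},t^{\pm1}]$-linear functional on the module of $\rho_{q,t}$, which has the standard forks as a basis. By [B, §3.1], its value on a fork with tine edge $T$ is a unit times $Q$, with $q_1=q_2=q$ and $\tau=t$.

Suppose $\rho_{z^r,z^s}(g)=1$. If $T$ is disjoint from $N$, the specialized polynomial $Q$ of $(N,gT)$ vanishes. By Lemmas 2.2 and 2.3, $g$ is central. The full twist acts by the scalar $q^{2n}t^2$, which has infinite order, so $g=1$. ∎

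Now let $Y=\{(x,y)\in(D\setminus P)^2:x\ne y\}$. Let $\mathcal L$ be the rank-one complex local system on $Y$ with monodromy $q_1$ for $x$ around a puncture, $q_2$ for $y$ around a puncture, and $\tau^2$ for $x$ around $y$.

**Proposition 2.4.** A braid acting by a scalar on $H_2(Y;\mathcal L)$ is central.

*Proof.* Compactify $Y$ by blowing up $D\times D$ at the points $(p,p)$, $p\in P$. The monodromies around the added divisors are $q_1$, $q_2$, $\tau^2$ and $q_1q_2\tau^2$, and none is $1$. Near each added point, $Y$ is thus homotopy equivalent to a circle or torus with nontrivial monodromy, which is $\mathcal L$-acyclic. So the natural map to locally finite homology, $H_2(Y;\mathcal L)\to H_2^{\rm lf}(Y;\mathcal L)$, is an isomorphism.

The square $T^\circ\times T'^\circ$ is a locally finite cycle. Let $N^\pm$ be chords just above and below $N$. The compact squares $N\times N^\pm$ define classes in $H_2(Y,\partial Y;\mathcal L^\vee)$.

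Write $Q=Q_0+Q_1$ according to the parity of $b_{ij}$. On $N\times N^\pm$, the principal branch of $\arg(y-x)$ at the intersection point near $(z_i,z_j')$ is close to $0$ if $b_{ij}$ is even, and close to $\pm\pi$ otherwise. The two intersection numbers are therefore nonzero multiples of $Q_0+\tau^{\mp1}Q_1$. If both vanish, then $Q=0$. Lemmas 2.2 and 2.3 now apply as before. ∎

## 3. Proof of Theorem B

Let $\lambda$ be the highest weight, and let $\alpha,\beta$ be the two roots. Let $v$ be a highest weight vector and $\mathbf v=v^{\otimes n}$. For distinct $p_1,\dots,p_n\in\mathbb C$ put
$$F=(x-y)^{(\alpha,\beta)/\kappa}\prod_i(x-p_i)^{-(\lambda,\alpha)/\kappa}(y-p_i)^{-(\lambda,\beta)/\kappa}\prod_{i<j}(p_i-p_j)^{(\lambda,\lambda)/\kappa},$$
$$\omega=\sum_{i\ne j}\frac{f_\alpha^{(i)}f_\beta^{(j)}\mathbf v}{(x-p_i)(y-p_j)}+\sum_i\left(\frac{(f_\alpha f_\beta)^{(i)}\mathbf v}{(x-y)(y-p_i)}+\frac{(f_\beta f_\alpha)^{(i)}\mathbf v}{(y-x)(x-p_i)}\right).$$
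Schechtman and Varchenko [SV] proved that $\int_\gamma F\omega\,dx\wedge dy$ solves the KZ equations for every flat family $\gamma$ of twisted $2$-cycles. This gives a linear map from $H_2(Y;\mathcal L)$ to the solution space, where $\mathcal L$ is determined by $F$. It intertwines the braid actions up to scalars.

The numbers $(\alpha,\beta)$, $-(\lambda,\alpha)$ and $-(\lambda,\beta)$ are all negative rationals. So $\mathcal L$ is of the form treated in Proposition 2.4.

We claim that the map is injective. The vectors $f_\alpha v$ and $f_\beta v$ are nonzero. Applying $e_\alpha$ and $e_\beta$ shows that $f_\alpha f_\beta v$ and $f_\beta f_\alpha v$ are independent, because
$$\langle\lambda-\beta,\alpha^\vee\rangle\langle\lambda-\alpha,\beta^\vee\rangle-\langle\lambda,\alpha^\vee\rangle\langle\lambda,\beta^\vee\rangle>0.$$
So the vectors occurring in $\omega$ are independent. Their coefficients, times $dx\wedge dy$, span all wedge products of two of the forms $d\log(x-p_i)$, $d\log(y-p_j)$, $d\log(x-y)$.

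By [ESV] and [STV, §4], these products span the twisted second cohomology, provided no sum of residues along a dense edge of the projective arrangement is a positive integer. Here all such sums lie in $\kappa^{-1}\mathbb Q$, and $\kappa\notin\mathbb Q$. Duality between homology and cohomology proves the claim.

By Proposition 2.4, a braid with trivial monodromy is central. On the solution $\prod_{i<j}(p_i-p_j)^{(\lambda,\lambda)/\kappa}\mathbf v$, the full twist acts by a scalar of infinite order. Hence the kernel is trivial. ∎

## 4. Proof of Theorem C

At $t=0$ the matrices of positive braids are nonnegative. For fixed $t>0$, however, errors could accumulate along long words. We control them by a finite system of inequalities, proved by induction on a normalized norm.

### 4.1. The matrices

Fix $q\in(0,1)$ and put $\delta=1-q$. Rescale Krammer's basis to $e_{ij}=q^ix_{ij}$, $1\le i<j\le4$. Then $\sigma_k$ acts as $P_k+tR_k$, where $P_k,R_k$ do not depend on $t$, the image of $R_k$ is $\mathbb Re_{k,k+1}$, and $\sigma_ke_{k,k+1}=tq^2e_{k,k+1}$. For $i<k$ and $j>k+1$,
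$$\begin{aligned}P_ke_{ik}&=\delta e_{ik}+qe_{i,k+1},& P_ke_{i,k+1}&=e_{ik},\\ P_ke_{k+1,j}&=\delta e_{k+1,j}+qe_{kj},& P_ke_{kj}&=e_{k+1,j}.\end{aligned}$$
Also $P_ke_{k,k+1}=0$, and $P_k$ fixes the remaining basis vector. For a positive braid $p$, let $P(p)$ be its matrix at $t=0$.

Let $\Delta$ be the half twist and $\Delta_3=\sigma_1\sigma_2\sigma_1$. By [K, Lemma 3.2],
$$\Delta e_{ij}=tq^4e_{5-j,5-i},\qquad \Delta_3e_{ij}=tq^3e_{4-j,4-i}\quad(j\le3).$$
We call $e_{ij}\mapsto e_{5-j,5-i}$ the *mirror symmetry*.

A set of pairs is *closed* if it contains $ik$ whenever it contains $ij$ and $jk$. We use the following result [K, §4, especially Lemmas 4.2–4.4].

**(K)** The set $Z(p)$ of zero rows of $P(p)$ is closed. For each closed set $S$ with closed complement, there is a positive divisor $w$ of $\Delta$ such that $S\subset Z(p)$ if and only if $w$ left-divides $p$. In particular, $P(p)=0$ if and only if $\Delta$ divides $p$.

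Each $P_k$ has a symmetric pattern of zeros. So the zero columns of $P(p)$ also form a closed set.

Let $f$ be the sum of coordinates and $\ell$ the exponent sum. Define
$$f_g=f\circ\rho(g),\qquad E(g)=\max_{i<j}|f_g(e_{ij})|,\qquad H(g)=E(g)\,(tq^4)^{-\ell(g)/6}.$$
The *height* $H$ is invariant under multiplication by $\Delta$ on either side. For small $t$, right multiplication by $\sigma_k^{\pm1}$ changes it by a factor between $t$ and $t^{-1}$.

### 4.2. The inequalities

Let
$$\Pi_k=\frac{(\sigma_k+q)(\sigma_k-tq^2)}{(1+q)(1-tq^2)}$$
be the spectral projection onto the fixed space of $\sigma_k$. Define three *triples* $\mathbf T_i=(a_i,b_i,c_i)$, where $\equiv$ means equality up to $O(t)$:
$$\begin{aligned}
\mathbf T_1&=(e_{12},e_{23},e_{13}),\\
\mathbf T_2&=\Pi_3\mathbf T_1\equiv\Big(e_{12},\ \frac{e_{23}+qe_{24}}{1+q},\ \frac{e_{13}+qe_{14}}{1+q}\Big),\\
\mathbf T_3&=\Pi_2\big((1+q)e_{12},(1+q)e_{34},qe_{14}\big)\equiv(e_{12}+qe_{13},\ e_{34}+qe_{24},\ qe_{14}).
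\end{aligned}$$
The *values* of a triple $(a,b,c)$ at $g$ are $A=|f_g(a)|$, $B=|f_g(b)|$ and $\Gamma=f_g(c)$. Its *size* is $\max(A,B,|\Gamma|)$.

We choose constants in this order: $M_3$ large, $M_1$ much larger, and $\theta>0$ small. Then $t$ tends to $0$. Put $L=\log(1/t)$, $\varepsilon=t^{1-\theta/10}$, and
$$M_2=(1-L^{-2})M_1,\qquad k_1=1,\quad k_2=(1+q)^{-\theta/2},\quad k_3=1+\theta,$$
$$\Phi(A,B)=(A+\varepsilon B)^{1/L}(B+\varepsilon A)^{1/L}(A+B)^{1-2/L},$$
$$\Psi(A,B)=t^{\theta/8}\min(A,B)^{1-\theta}\max(A,B)^\theta+t^{1/4}(A+B).$$
Both functions are symmetric, nondecreasing, concave and homogeneous of degree one. Moreover $e^{-2}(A+B)\le\Phi\le A+B$, and $\Phi$ has Lipschitz constant $O(1/\varepsilon)$.

Call $g$ *good* if $f_g(e_{k,k+1})\ge0$ for $k=1,2,3$, and the values of each $\mathbf T_i$ at $g$ satisfy
$$-k_i\Psi(A,B)\le\Gamma\le M_i\Phi(A,B).\tag{1}$$
Up to a positive factor and interchanging $A$ and $B$, the values of $\mathbf T_1'=(e_{23},e_{34},e_{24})$ at $g$ are those of $\mathbf T_1$ at $g\Delta$. We treat $\mathbf T_1'$ as a triple of type 1.

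Put $u=P_2e_{12}=\delta e_{12}+qe_{13}$ and $u'=P_2e_{34}=\delta e_{34}+qe_{24}$. The following table gives images of the triples up to $O(t)$. A word lists generators in order of application, so $321$ means $\sigma_1\sigma_2\sigma_3$.

| Triple | Word | Image | Case |
|---|---|---|---|
| $\mathbf T_1$ | 321 | $q\mathbf T_1'$ | (a) |
| $\mathbf T_2$ | 3 | $\mathbf T_2$ | (a) |
| $\mathbf T_3$ | 2 | $\mathbf T_3$ | (a) |
| $\mathbf T_1$, $\mathbf T_2$ | 1 | $(0,\ qc_i+\delta b_i,\ b_i)$ | (b) |
| $\mathbf T_1$ | 2 | $(u,\ 0,\ e_{12})$ | (b) |
| $\mathbf T_2$ | 23 | $(P_3u,\ 0,\ a_3/(1+q))$ | (b) |
| $\mathbf T_3$ | 1 (3 is its mirror) | $q\mathbf T_1'+(0,P_1u',0)$ | (c) |
| $\mathbf T_1$ | 33 | $q^2\mathbf T_1+(1-q^2)\mathbf T_2$ | (d) |
| $\mathbf T_2$ | 21 | $\frac q{1+q}\big((1+q)e_{23},\ e_{34},\ e_{24}\big)$ | (e) |
| $\mathbf T_1$ | 322 | $(a_3-qu,\ qu',\ c_3+\delta u)$ | (f) |
| $\mathbf T_2$ | 22 | $\big(a_3-qu,\ \frac{qu'}{1+q},\ \frac{c_3+u}{1+q}\big)$ | (f) |

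The rows (a) are exact; for the first, use $\sigma_1\sigma_2\sigma_3=\Delta\Delta_3^{-1}$. For each triple, every positive braid of length at least three has one of the listed words as a right divisor. For $\mathbf T_1$ this uses $31=13$ and $323=232$.

### 4.3. The induction

Put $\psi(g)=E(g)L^{\ell(g)}$. Say that $g$ *descends to* $m$ if $g=mp$, with $p$ positive of length $36$, and $\psi(m)\le\psi(g)$. For small $t$ this implies
$$t^{36}H(g)\le H(m)\le t^5H(g).$$
Let $X_0=\{\Delta^kp: k\in\mathbb Z,\ p\text{ positive},\ \ell(p)<36\}$. Let $X$ be the set of braids joined to $X_0$ by a finite, possibly empty, chain of descents. Then $X$ is $\Delta$-invariant, and each sublevel set of $H$ in $X$ is finite modulo $\Delta$.

**Proposition 4.1.** For all sufficiently small $t$, we have $X=B_4$ and every braid is good.

This implies Theorem C. If $p$ is a fixed positive braid not divisible by $\Delta$, then by (K) the height of $\Delta^kp$ is comparable to $t^{-\ell(p)/6}$. Hence, for small $t$, $H>1$ on $X\setminus\langle\Delta\rangle$. Also $\det\rho(g)=(tq^4)^{\ell(g)}$. So $\rho(g)=1$ forces $\ell(g)=0$ and $H(g)=1$, whence $g=1$. On the preimage of a compact subset of $GL_6(\mathbb R)$, both $|\ell|$ and $H$ are bounded. That preimage is therefore finite, which gives discreteness.

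Suppose the proposition fails along a sequence $t\to0$. For each such $t$, choose $g\in X$ of least height that is either not good or has a neighbour $g\sigma_k^{\pm1}$ outside $X$.

We pass to subsequences freely. A *nearby* braid is one of the form $gw$, with $w$ independent of $t$. We write $O^*(x)$ for $O(L^Cx)$ with some constant $C$. A quantity is *negligible at $v$* if it is $O(L^{-C})E(v)$ for every $C$. The letters $C,\eta$ denote positive constants independent of $t$, which may change from line to line.

**Lemma 4.2.** Every nearby braid $v$ lies in $X$ and satisfies
$$f_v(e_{ij})\ge-O^*(t^{\theta/8})E(v)\quad\text{for all }i<j.\tag{2}$$

*Proof.* Suppose first that $v=\Delta^kp$, with $p$ a fixed positive braid not divisible by $\Delta$. For every prefix $p'$ of $p$,
$$f_{\Delta^kp'}=(tq^4)^k\big(f\circ P(p')+O(t)\big),\tag{3}$$
and $f\circ P(p')$ is nonnegative and nonzero. Both assertions follow.

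Otherwise the distance from $g$ to $X_0$ tends to infinity, so $g$ has arbitrarily long chains of descents in $X$. Fix a large constant $d$. Descending from $g$ and multiplying by a power of $\Delta$, we find a nearby $m_0\in X$ with $H(m_0)\le t^dH(g)$ and $m_0^{-1}v$ positive. Let $m$ minimize $\psi$ on the finite set
$$\mathcal M=\{m\in X:\ m^{-1}v\text{ positive},\ H(m)\le t^dH(g),\ \ell(m)\ge\ell(m_0)-252\}.$$
We may assume that $p=m^{-1}v$ is fixed. By minimality of $g$, all braids within distance $36$ of $m$ or $m\Delta$ lie in $X$ and are good. In particular (2) holds at $m$.

Of the six numbers $|f_m(e_{ij})|/E(m)$, one equals $1$. So for some $\nu\in\{0,\dots,5\}$, none lies in $(L^{-7\nu-7},L^{-7\nu})$. Let $S$ be the set of pairs whose number is at least $L^{-7\nu}$. Then $f_m(e_{ij})>0$ for $ij\in S$.

We claim that the closure $\bar S$ has closed complement. The upper bound for $\mathbf T_1$ at $m$ shows that if $13\in\bar S$, then $12$ or $23$ lies in $\bar S$. Now suppose $14\in\bar S$ but $12,24\notin\bar S$. Then $23$ or $34$ is not in $\bar S$.

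- If $23\notin\bar S$, then $13\notin\bar S$, so $14\in S$. This contradicts the upper bound for $\mathbf T_1$ at $m\sigma_3$.
- If $34\notin\bar S$, then again $14\in S$. This contradicts the same bound at $m\sigma_3^{-1}$, since $\sigma_3^{-1}e_{i3}=e_{i4}+O(1)e_{34}$.

Mirror symmetry completes the proof of the claim.

Suppose $S\subset Z(p)$. By (K), $p$ has a left divisor $w$ of length at most six with $S\subset Z(w)$. Then $E(mw)=O(L^{-7})E(m)$, so $\psi(mw)<\psi(m)$. Thus $mw\notin\mathcal M$, which means $H(mw)>t^dH(g)$. Descend from $mw$ within $X$ to the first $m'$ with $H(m')\le t^dH(g)$. Then $\psi(m')<\psi(m)\le\psi(m_0)$ and $H(m')\ge t^{36}H(m_0)$. Since
$$\psi=H\cdot\big(L(tq^4)^{1/6}\big)^{\ell}\qquad\text{and}\qquad L(tq^4)^{1/6}\le t^{1/7},$$
we get $\ell(m_0)-\ell(m')\le7\cdot36=252$. So $m'\in\mathcal M$, contradicting the choice of $m$.

Hence some row of $P(p)$ indexed by $S$ is nonzero, and $E(v)\ge\eta L^{-35}E(m)$. It follows that
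$$\eta L^{-35}E(m)\le E(mp')\le CE(m)$$
for every prefix $p'$ of $p$. Removing $36$ letters at a time gives descents from $v$ to within distance $36$ of $m$. So $v\in X$. Finally, $f_v=f_m\circ P(p)+O(t)E(m)$ gives (2). ∎

It remains to show that $g$ is good.

If a nearby $v$ is not in $X_0$, it has a descent. For each triple we can then write $v=hp$, with $p$ a word from the table and
$$E(h)=O^*(E(v)),\qquad E(v)=O(E(h)),\qquad H(h)=O^*(t^{1/6})H(v).\tag{4}$$
Evaluating the table entry by $f_h$ gives the values at $v$, with error $O^*(t)E(v)$.

### 4.4. Signs and sizes

**Lemma 4.3.** For every nearby $v$ and every $k$, $f_v(e_{k,k+1})\ge0$.

*Proof.* Put $v'=v\sigma_k^{-1}$. The matrices give
$$E(v')\le C\big(E(v)+|f_{v'}(e_{k,k+1})|\big).$$
If $f_v(e_{k,k+1})<0$, then $f_{v'}(e_{k,k+1})<0$, and this entry is negligible at $v'$ by (2). So $H(v')=O(t^{1/6})H(v)$. After boundedly many repetitions we reach a braid in $X$ that is lower than $g$ and not good, a contradiction. ∎

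Call $P(p)e_{k,k+1}$ an *arc vector*, for $p$ a fixed positive braid. By Lemma 4.3 at $vp$, the functional $f_v$ is at least $-O(t)E(v)$ on each arc vector.

Up to $O(t)$, the vectors $a_i$, $b_i$, $qc_i+\delta a_i$ and $qc_i+\delta b_i$ are nonnegative combinations of arc vectors. This follows from mirror symmetry of $\mathbf T_3$ and the identities
$$(1+q)b_2\equiv P_3e_{23}+qe_{23},\qquad a_3\equiv u+qe_{12},\qquad qc_i+\delta b_i\equiv P_1b_i\quad(i=1,2),$$
$$qc_1+\delta a_1=u,\qquad qc_2+\delta a_2\equiv\frac{P_3u+qu}{1+q},\qquad qc_3+\delta a_3\equiv P_3u.$$
Hence at nearby braids every triple satisfies
$$q\Gamma\ge-\delta\min(A,B)-O(t)E.\tag{5}$$
In case (d), let $A,B$ be values of $\mathbf T_1$ at $v$, and $A_2,B_2$ those of $\mathbf T_2$ at $h$. The first identity gives
$$A=A_2,\qquad B\le CB_2+O^*(t)E(v).\tag{6}$$

Call a triple *large at $v$* if its size is at least $L^{-C}E(v)$ for some $C$. Along a subsequence, each triple is either large or negligible.

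Put $w_1=\Delta_3^{-1}$, $w_2=\sigma_3$ and $w_3=\sigma_2$. Replacing $v$ by $vw_i$ rescales the values of $\mathbf T_i$, possibly interchanging $A$ and $B$. It therefore does not affect the validity of either inequality (1) for $\mathbf T_i$.

**Lemma 4.4.** For nearby $v$, either $H(vw_i)=O(t^{1/2})H(v)$, or $\mathbf T_i$ is large at $vw_i$. If $H(vw_i)\ge H(v)$, then $\mathbf T_i$ has size at least $\eta t^{1/2}E(v)$ at $v$.

*Proof.* Let $s,s'$ be the sizes at $v$ and $vw_i$.

For $i=1$, the matrix of $w_1$ is $O(1/t)$, and its action modulo the span of $\mathbf T_1$ does not depend on $t$. Hence $s'=s/(tq^3)$ and $E(vw_1)\le C(E(v)+s')$. Both assertions follow, since $\ell(w_1)=-3$.

For $w_i=\sigma_k$, assume $H(vw_i)\ge t^{1/2}H(v)$. Then $E(vw_i)\ge\eta t^{2/3}E(v)$, so $f_{vw_i}(e_{k,k+1})=O(t)E(v)$ is negligible at $vw_i$. Each of the other five basis vectors occurs in $\mathbf T_i$ with positive coefficient at $t=0$. By (2), $s=s'\ge\eta E(vw_i)$. Both assertions follow. ∎

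### 4.5. The upper bounds

**Lemma 4.5.** The upper bounds in (1) hold at every nearby braid.

*Proof.* Suppose one fails at $v$. Failures cannot occur at nearby braids lower than $g$. So, applying Lemma 4.4 boundedly often, we may assume that the failing triple is large. Then
$$\Gamma>M_i\Phi(A,B),\qquad \Gamma\ge L^{-C}E(v).\tag{7}$$
It suffices to find a large failing triple at the braid $h$ of (4), since iterating then takes us below $g$. Suppose there is none. Then every triple at $h$ satisfies its upper bound up to a negligible error. All inequalities in the rest of this proof hold up to negligible errors.

First, $v\notin X_0$, so (4) is available. Indeed, on $X_0$, equation (3) and the closedness of the zero columns give $\Gamma\le C(A+B)$. Only finitely many $p$ occur, so $C$ depends only on $q$. This contradicts (7) when $M_3$ is large.

*Case (a).* The same large failure occurs at $h$.

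*Cases (b) and (c).* Coordinatewise, the image of $c$ is at most $\delta^{-1}$ times the image of $a+b$. By (2) at $h$, we get $\Gamma\le\delta^{-1}(A+B)$, contradicting (7). This argument needs only $E(h)=O^*(t^{-\theta/10})E(v)$.

*Case (d).* Concavity and (6) give
$$\Gamma\le M_1\Phi(A,B)-(1-q^2)(M_1-M_2)\Phi(A_2,B_2)\le(M_1-\eta L^{-2})\Phi(A,B).$$
The errors in the arguments of $\Phi$ contribute $O^*(t/\varepsilon)E(v)$, which is negligible. This contradicts (7).

*Case (e).* If $A<\varepsilon B$, then $E(v\sigma_1^{-1})=O(t^{-\theta/10})E(v)$, and the argument of case (b) applies with $h=v\sigma_1^{-1}$. If $A\ge\varepsilon B$, the bound for $\mathbf T_1'$ at $h$ gives
$$\Gamma\le M_1\Phi\big(A/(1+q),B\big)\le M_1(1-\eta/L)\Phi(A,B).$$
This contradicts (7), as $M_2=M_1(1-L^{-2})$.

*Case (f).* At $t=0$ we have, coordinatewise, $u\le a_3\le\delta^{-1}(a_3-qu)$ and $b_3\le\delta^{-1}u'$. By (2) and the bound for $\mathbf T_3$ at $h$, we get $\Gamma\le CM_3(A+B)$, with $C$ depending only on $q$. This contradicts (7) when $M_1/M_3$ is large. ∎

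Apply Lemma 4.5 to $\mathbf T_1$ at $v\sigma_2$, and use mirror symmetry. For every nearby $v$ we obtain
$$f_v(e_{12})\le M_1f_v(u)+O(t)E(v),\qquad f_v(e_{34})\le M_1f_v(u')+O(t)E(v).\tag{8}$$

### 4.6. The lower bounds

Suppose that $\Gamma<-k_i\Psi(A,B)$ for $\mathbf T_i$ at $g$, and write $E=E(g)$. The same failure occurs at $gw_i$, so $H(gw_i)\ge H(g)$. By Lemma 4.4 and (5), $\max(A,B)\ge\eta t^{1/2}E$.

Compare (5) first with the second term of $\Psi$, and then with the first term. This gives
$$\min(A,B)\ge\eta t^{1/8}\max(A,B).$$
Thus errors $O^*(t)E$ and $O(t^{1/4})(A+B)$ are of smaller order than both $\min(A,B)$ and the first term of $\Psi(A,B)$. We absorb them into factors $1+o(1)$.

By (3), $g\notin X_0$. Write $g=hp$ as in (4). The braids $h$ and $h\Delta$ are good, since they are lower than $g$. We exclude each case.

*Case (a).* The failure would also occur at $h$ or $h\Delta$.

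*Case (b).* Here $\min(A,B)=O^*(t)E$, which is impossible.

*Case (c).* Since $P_1u'$ is an arc vector, monotonicity gives $\Gamma\ge-(1+o(1))\Psi(A,B)$. But $k_3>1$.

*Case (d).* By concavity,
$$\Gamma\ge-(1+o(1))\Psi(A,B)+(1-q^2)(1-k_2)\Psi(A_2,B_2).$$
By (6), $\Psi(A_2,B_2)\ge\eta\Psi(A,B)$. So $\Gamma\ge-\Psi(A,B)$.

*Case (e).* Here
$$\Gamma\ge-(1+o(1))\Psi\big(A/(1+q),B\big)\ge-\big((1+q)^{-\theta}+o(1)\big)\Psi(A,B).$$
But $k_2>(1+q)^{-\theta}$.

*Case (f).* Let $A_3,B_3,\Gamma_3$ be the values of $\mathbf T_3$ at $h$, and put $U=f_h(u)$. By the table, Lemma 4.3 and (8), up to the errors just described,
$$A=A_3-qU,\qquad 0\le U\le A_3\le CU,\qquad B_3\le CB.$$
Here $C$, and the constants in $O(\theta)$ below, depend only on $q$ and $M_1$. Put $\mu=t^{\theta/8}(B/A)^\theta$. The lower bound for $\mathbf T_3$ at $h$ gives
$$\Gamma_3\ge-(1+O(\theta))\mu A_3.\tag{9}$$
If $B\le A$, then $\mu\to0$ and the table gives $\Gamma>0$, which is absurd. So $A\le B$, and our assumption implies $\Gamma<-k_i\mu A$.

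For $i=1$ we have $\Gamma=\Gamma_3+\delta U$, so (9) yields
$$(\delta-q\mu)U\le O(\theta)\,\mu A_3.$$
On the other hand, (8) at $g$ gives
$$q\Gamma+\delta A=f_g(u)\ge(M_1^{-1}-o(1))A.$$
Hence $\delta-q\mu\ge1/(2M_1)$, and in particular $\mu\le\delta/q$. Since $A_3\le CU$, these inequalities are incompatible for small $\theta$.

For $i=2$ we have $(1+q)\Gamma=\Gamma_3+U$, so (9) yields
$$\big(1-q(1+q)\mu\big)U+q\mu A_3\le O(\theta)\,\mu A_3.$$
By (5), $q\mu\le(1+O(\theta))\delta$. So the coefficient of $U$ is at least $q^2-O(\theta)$. This too is impossible for small $\theta$.

Thus $g$ is good. By Lemma 4.2 its neighbours lie in $X$. This contradicts the choice of $g$, and proves Proposition 4.1 and Theorem C. ∎
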